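\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}{Question}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Markov functions of Euclidean Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the measurable functions of Brownian motion in $\RR^n$ which are Markov processes for every initial law.
\end{abstract}

\maketitle

\section{Introduction}

A function of a Markov process is rarely Markov, and the exceptions have been studied since the fifties (cf. \cite{BR}, \cite{Dyn}, \cite{RP}). For Brownian motion the classical exceptions are reflected Brownian motions and Bessel processes. Walsh \cite{Wal} determined the continuous functions $\RR\to\RR$ which turn Brownian motion into a Markov process, and Wang and Chen \cite{WC} treated continuous functions $\RR^n\to\RR$.

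There are many more examples if the target is arbitrary. The projection to the orbit space of a closed group of isometries preserves the Markov property (cf. \cite{GM}). This accounts for Dyson's eigenvalue processes, Wishart processes and Brownian motions on flat orbifolds. Other examples, such as the octonionic Hopf map $\RR^{16}\to\RR^9$, are not orbit maps. In this paper we find all examples, in every dimension and without any continuity assumption.

\begin{defn}
A Borel map $f$ from $\RR^n$ to a standard Borel space is a \emph{Markov function} if, for Brownian motion $B$ with any initial law, the process $(f(B_t))_{t\ge0}$ is Markov in its own filtration. Two Borel maps on $\RR^n$ are \emph{equivalent} if they generate the same $\sigma$-algebra modulo Lebesgue null sets.
\end{defn}

The answer involves the following notion of Mendes and Radeschi \cite{MR}. A \emph{Laplacian algebra} on a Euclidean space $V$ is a unital algebra $A$ of polynomials which contains $|v|^2$ and is preserved by $\Delta$. Denote by $V/A$ the space obtained by identifying the points of $V$ which are not separated by $A$. The automorphisms of $A$ which fix $|v|^2$ and commute with $\Delta$ form a compact group $\Aut(A)$ acting on $V/A$, see Section \ref{S:prel}.

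\begin{thm}\label{T:main}
Let $f$ be a Markov function on $\RR^n$. Then there are an isometric identification of $\RR^n$ with a product $E\times V$ of Euclidean spaces, a Laplacian algebra $A$ on $V$, and a closed subgroup $\Gamma\subset\Iso(E)\times\Aut(A)$ acting cocompactly on $E$, such that $f$ is equivalent to the projection
\begin{equation}\label{E:model}
\pi:E\times V\longrightarrow (E\times V/A)/\Gamma .
\end{equation}
Conversely, every such projection is a Markov function.
\end{thm}

For $n=1$ one obtains the constants and the maps $x$, $|x-a|$, $e^{i\lambda x}$ and $\cos\lambda(x-a)$. A simple example involving both factors is $(u,v)\mapsto e^{iu}v$ on $\RR\times\mathbb C$. The Clifford systems used in \cite{Rad} provide infinitely many examples which are not orbit maps.

The classification has the following consequence.

\begin{cor}\label{C:poly}
Every Markov function on $\RR^n$ is equivalent to a map $\RR^n\to\RR^k$ whose components are finite sums of terms $p(x)\cos(\scal{\lambda,x}+\theta)$, with $p$ a polynomial. If the $\sigma$-algebra of the function contains a set of finite positive measure, the components can be chosen to be polynomials.
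\end{cor}

The closest geometric results concern decompositions which are assumed to be equidistant. Lytchak and Radeschi \cite{LR} proved that closed singular Riemannian foliations of spheres are given by polynomial maps, and \cite{MR} relates Laplacian algebras to equidistant decompositions of spheres into smooth submanifolds. In Euclidean space, Riemannian submersions and regular Riemannian foliations are given by groups of screw motions \cite{GW}, \cite{SW}, and equidistant foliations with connected leaves have an affine leaf \cite{Bol}. In our setting equidistance and regularity have to be proved, and the fibers may be non-compact and have infinitely many components.

The proof has three steps. First, the Markov property implies that the heat semigroup preserves the functions of $f$. This produces the subspace $E$ and many functions of $f$ which are polynomial along $V$. Second, a volume growth argument shows that the $E$-components of their gradients are locally constant on generic fibers (Proposition \ref{P:key}). Finally, we use this rigidity to construct the elements of $\Gamma$.

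Our argument needs the Markov property for more than one initial law. We do not know the answer to the following question. Its analogue for Brownian motion with drift has a negative answer \cite{RP}.

\begin{quest}
Assume only that $f(B_t)$ is a time-homogeneous Markov process when $B_0=0$. Is $f$ equivalent to a Markov function?
\end{quest}

\section{Preliminaries}\label{S:prel}

We scale time so that Brownian motion has the semigroup $P_t=e^{t\Delta}$. If $F$ is bounded and $t>0$, then $P_tF$ has bounded derivatives of all orders and extends to an entire function. The operator $P_t$ is injective on $L^\infty$, as one sees from the Fourier transform.

Let $A$ be a Laplacian algebra on $V$. The commutator of $\Delta$ with multiplication by $|v|^2$ is four times the Euler operator plus a constant. Therefore $A$ is graded and $\Aut(A)$ preserves the grading. The first statement of the next lemma is known, and we recall the argument from \cite{LR} and \cite{MR}.

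\begin{lem}\label{L:alg}
The algebra $A$ is finitely generated. The group $\Aut(A)$ is compact and acts continuously on $V/A$.
\end{lem}

\begin{proof}
If $p\in A$ is homogeneous of degree $k$, then $(\operatorname{ad}\Delta)^kp=2^kk!\,p(\partial)$. Hence $p(\partial)$ preserves $A$. This operator is adjoint to multiplication by $p$ for the inner product $(p,q)\mapsto(p(\partial)q)(0)$. Consequently, the orthogonal projection $\RR[V]\to A$ is $A$-linear and preserves degrees. Choose homogeneous $\rho_1,\dots,\rho_k\in A$ of positive degrees, including $|v|^2$, which generate the same ideal of $\RR[V]$ as all elements of $A$ vanishing at $0$. Projecting a relation $p=\sum a_i\rho_i$ to $A$ and using induction on the degree, we see that the $\rho_i$ generate $A$. Thus the proper map $\rho=(\rho_1,\dots,\rho_k)$ identifies $V/A$ with a closed subset of $\RR^k$.

The formula for $p(\partial)$ also shows that $\Aut(A)$ preserves the inner product. So it is a closed subgroup of the product of the orthogonal groups of the graded pieces of $A$.

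The mean of a homogeneous polynomial $p$ over the unit sphere is zero in odd degree, and a fixed multiple of $\Delta^jp$ in degree $2j$. Hence it is preserved by every $\alpha\in\Aut(A)$. The images of the spherical measure under $\rho$ and under $(\alpha\rho_1,\dots,\alpha\rho_k)$ thus have the same moments, and therefore the same support. By homogeneity, for every $v\in V$ there is $v'\in V$ with
\begin{equation}\label{E:action}
(\alpha p)(v')=p(v)\qquad\text{for all }p\in A .
\end{equation}
We define the action by $\alpha[v]=[v']$.
\end{proof}

The group $\Iso(E)\times\Aut(A)$ acts properly on $E\times V/A$, so the target of \eqref{E:model} is locally compact and metrizable. We can now prove the converse part of Theorem \ref{T:main}.

\begin{prop}
The projection \eqref{E:model} is a Markov function.
\end{prop}

\begin{proof}
For $p\in A$, $a>0$ and $c=(1+4at)^{-1}$, completing the square gives
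\[
P_t\big(p\,e^{-a|\cdot|^2}\big)(v)=c^{\dim V/2}\,e^{-ac|v|^2}\,(e^{ct\Delta}p)(cv).
\]
By the Stone--Weierstrass theorem, the functions $p\,e^{-a|v|^2}$ span a dense subspace of $C_0(V/A)$. Hence the heat semigroup of $V$ descends to $V/A$ and commutes there with $\Aut(A)$. The heat semigroup of $E$ commutes with $\Iso(E)$. Therefore the law of $\pi(B_t)$, given $B_0=x$, depends only on $\pi(x)$. Together with the Markov property of $B$, this proves the claim.
\end{proof}

\section{Geometry of the fibers}

\subsection{A continuous version}
From now on, $f$ is a Markov function on $\RR^n$.

\begin{lem}\label{L:cont}
The map $f$ is equivalent to a continuous map $\Phi:\RR^n\to\RR^{\mathbb N}$ with bounded components and with the following property. If a bounded Borel function $F$ is constant on the fibers of $\Phi$, then so is $P_tF$.
\end{lem}

\begin{proof}
We may assume that $f$ is not constant. Let $\mathcal A\subset L^\infty(\RR^n)$ consist of the classes of bounded Borel functions of $f$. We claim that $P_t\mathcal A\subset\mathcal A$.

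Let $F\in\mathcal A$, $t>0$ and $w=P_tF$. Let $w_x\in\mathcal A$ be the conditional expectation of $w$ given $f$, with respect to the law of $B_1$ for $B_0=x$. Suppose that $f(x)\ne f(y)$ and use the initial law $(\delta_x+\delta_y)/2$. Then $f(B_0)$ determines $B_0$. The conditional expectation of $F(B_{1+t})$ given $f(B_0)$ and $f(B_1)$ is thus $w_{B_0}(B_1)$. By the Markov property it is a function of $f(B_1)$. All Gaussian laws involved are equivalent to Lebesgue measure, so $w_x=w_y$. As $f$ is not constant, $w_x$ is one and the same element $w'$ of $\mathcal A$ for all $x$. Taking expectations, we get $P_1(w-w')=0$. Hence $w=w'$, which proves the claim.

Choose a sequence $\Phi_j$ which is dense, for locally uniform convergence, in the set of continuous elements of $\mathcal A$, and put $\Phi=(\Phi_j)$. A continuous map on a $\sigma$-compact space has a Borel section over its image. So a bounded Borel function $F$ which is constant on the fibers of $\Phi$ is a Borel function of $\Phi$, and lies in $\mathcal A$. Then $P_tF$ is a continuous element of $\mathcal A$, hence constant on the fibers. Conversely, every $F\in\mathcal A$ agrees almost everywhere with $\limsup_kP_{1/k}F$, which is constant on the fibers.
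\end{proof}

Only the property stated in Lemma \ref{L:cont} will be used. A \emph{fiber} is a fiber of $\Phi$, and we write $x\sim x'$ if $\Phi(x)=\Phi(x')$. A function is \emph{basic} if it is constant on fibers, and a set is \emph{saturated} if it is a union of fibers. By truncation, $P_t$ preserves basic Borel functions of polynomial growth. If such a function is smooth, then its Laplacian is basic as well.

Let $N$ be the space of all vectors $e$ with $x+se\sim x$ for all $x\in\RR^n$ and $s\in\RR$. The restriction of $\Phi$ to $N^\perp$ still has the property in Lemma \ref{L:cont}. A description \eqref{E:model} of its fibers gives one for $\Phi$, after replacing $E$ by $N\times E$ and $\Gamma$ by $N\times\Gamma$. Thus we may and will assume that
\begin{equation}\label{E:N}
N=0 .
\end{equation}

The fibers are equidistant:

\begin{lem}\label{L:equi}
The distance function to any non-empty saturated set is basic. In particular, if $x\sim x'$ and $y\in\RR^n$, then there is $y'\sim y$ with $|x'-y'|\le|x-y|$.
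\end{lem}

\begin{proof}
For an open set $O$, the formula for the Gaussian kernel gives
\[
d(x,O)^2=-\lim_{t\to0}4t\log P_t1_O(x).
\]
So the claim holds for open saturated sets. Given a fiber $L$, let $O_k$ be the preimage under $\Phi$ of the ball of radius $1/k$ around $\Phi(L)$, for some metric on $\RR^{\mathbb N}$. Bounded sequences $x_k\in O_k$ accumulate only in $L$, so $d(x,O_k)\to d(x,L)$. The general case follows by taking an infimum over fibers.
\end{proof}

\subsection{An affine soul}
We adapt the soul construction of Cheeger and Gromoll \cite{CG}, compare \cite{Bol}.

\begin{prop}\label{P:soul}
There is a saturated affine subspace $E\subset\RR^n$ such that the distances between the fibers contained in $E$ are bounded.
\end{prop}

\begin{proof}
Fix a fiber $L$ and $o\in L$, and put $r=d(\cdot,L)$. Call a non-empty set \emph{admissible} if it is closed, convex and saturated and $r$ is bounded on it. We first show that admissible sets exist.

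If $r$ is bounded, take $\RR^n$. Otherwise let $S_t=\{r\ge t\}$. By Lemma \ref{L:equi}, the $1$-Lipschitz functions $t-d(\cdot,S_t)$ are basic and vanish at $o$. Along some sequence $t\to\infty$ they converge to a basic function $b$. If $m$ is the midpoint of $x_0$ and $x_1$, and $z\ne m$, then
\[
|x_0-z|+|x_1-z|\le 2|m-z|+|x_0-m|^2/|m-z| .
\]
Choosing $z\in S_t$ nearest to $m$, we see that $b$ is convex. Suppose that $r$ is unbounded on $\{b\le0\}$. By Lemma \ref{L:equi}, this set then contains points $x_k$ with $|x_k-o|=r(x_k)\to\infty$. The segments from $o$ to $x_k$ subconverge to a unit speed ray $c$ in $\{b\le0\}$ with $r(c(t))=t$. But then $b(c(1))\ge1$, a contradiction. So $\{b\le0\}$ is admissible.

Let $C$ be an admissible set of the smallest possible dimension $k$. For $x\in C$, denote by $K_x$ the tangent cone of $C$ at $x$. With $Z$ a standard Gaussian vector, we have
\[
\lim_{t\to0}\frac1{2t}P_t\big(d(\cdot,C)^2\big)(x)=\mathbb E\,d(Z,K_x)^2 .
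\]
The left side is basic. The right side equals $n-k$ in the relative interior of $C$, and is larger on the relative boundary $\partial C$. Hence $\partial C$ is saturated.

Suppose that $\partial C$ is not empty. Then $d(\cdot,\partial C)$ is basic and concave on $C$. It attains its maximum, since some compact subset of $C$ meets all fibers in $C$. The set of maximum points is admissible and of dimension less than $k$, which is impossible. Therefore $C$ is an affine subspace.
\end{proof}

Choose the origin in $E$, put $V=E^\perp$, and write points as $x=(u,v)\in E\times V$. The function $|v|=d(x,E)$ is basic. A subscript $u$ or $v$ on $\nabla$ or $\Delta$ indicates the variable in which it acts.

\subsection{Functions which are polynomial along $V$}
Let $\PP$ be the algebra of all basic functions which are polynomials in $v$, and whose coefficients are real analytic functions of $u$, bounded together with all their derivatives.

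\begin{lem}\label{L:P}
The algebra $\PP$ separates fibers and is preserved by $\Delta_u$ and by $\Delta_v$.
\end{lem}

\begin{proof}
Let $(u,v)\sim(u',v')$ and $0\le s\le1$. By Lemma \ref{L:equi} there is $y'\sim(u,sv)$ at distance at most $(1-s)|v'|$ from $(u',v')$. Since $d(y',E)=s|v'|$, this forces $y'=(u',sv')$. Hence, if $F$ is basic, so is $F(u,sv)$. For smooth basic $F$ we differentiate at $s=0$ and find that all homogeneous terms of its Taylor series in $v$ are basic.

For $F=P_t\Phi_j$ these terms lie in $\PP$, and the series converges everywhere. As $P_t\Phi_j\to\Phi_j$ for $t\to0$, the algebra $\PP$ separates fibers.

If $\varphi\in\PP$ is homogeneous of degree $d$ in $v$, then $\Delta_u\varphi$ and $\Delta_v\varphi$ are the terms of degrees $d$ and $d-2$ of the basic function $\Delta\varphi$. So both are basic.
\end{proof}

By the product rule, $\scal{\nabla_u\varphi,\nabla_u\psi}$ and $\scal{\nabla_v\varphi,\nabla_v\psi}$ lie in $\PP$ whenever $\varphi,\psi\in\PP$.

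\section{Rigidity along the soul}

\subsection{Regular fibers}
Consider the vector spaces
\[
H_x=\{\nabla\psi(x):\psi\in\PP\},\qquad E_x=\{\nabla_u\psi(x):\psi\in\PP\}\subset E .
\]
Their dimensions are ranks of Gram matrices with basic entries, so they are basic functions of $x$. The set $\Omega$ on which both dimensions are maximal is therefore saturated. It is open, and by analyticity it is dense.

Given $x\in\Omega$, choose $q=(q_1,\dots,q_r)\in\PP^r$ such that the gradients $\nabla q_i(x)$ form a basis of $H_x$. We call $q$ a \emph{chart} at $x$. The Gram matrix of these gradients is constant on the fiber $L$ of $x$, so $q$ is a chart at every point of $L$. If $U\subset\Omega$ is an open set on which $q$ is a submersion with connected level sets, then every element of $\PP$ is a function of $q$ on $U$. By Lemma \ref{L:P}, these level sets are the intersections of the fibers with $U$. In particular, $L$ is a closed submanifold whose normal space at $x$ is $H_x$.

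Since $|v|$ is constant on $L$, all derivatives of $q$ are bounded on the $1$-neighborhood of $L$. So the implicit function theorem applies in balls of a uniform radius around the points of $L$, with uniform bounds. For the ball $D_R$ of radius $R\ge1$ around the origin we obtain
\begin{equation}\label{E:growth}
\vol(L\cap D_R)\le C_LR^n .
\end{equation}

\subsection{Moving along gradients}
In the next lemma, $\nabla^*$ and $\Delta^*$ stand either for $\nabla$ and $\Delta$, or for $\nabla_u$ and $\Delta_u$.

\begin{lem}\label{L:move}
Let $\psi\in\PP$ and $\Psi=\id+\nabla^*\psi$.
\begin{enumerate}
\item For $\varphi\in\PP$, the Taylor coefficients of $\varphi(x+t\nabla^*\psi(x))$ at $t=0$ are elements of $\PP$. The map $\Psi$ sends fibers into fibers.
\item Suppose that $\nabla^*\chi(\Psi(x))=-\nabla^*\psi(x)$ for some point $x$ and some $\chi\in\PP$. Then $\Psi$ maps the fiber of $x$ bijectively onto the fiber of $\Psi(x)$, with inverse $\id+\nabla^*\chi$.
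\end{enumerate}
\end{lem}

\begin{proof}
The operator $(\operatorname{ad}\Delta^*)^k\varphi$ preserves $\PP$ and has order at most $k$. Its part of order $k$ is $2^k\sum(\partial_{i_1}\cdots\partial_{i_k}\varphi)\,\partial_{i_1}\cdots\partial_{i_k}$, where the indices run over the variables of $\Delta^*$. Commuting it $k$ times with multiplication by $\psi$, we obtain multiplication by a non-zero constant times $D^k\varphi(\nabla^*\psi,\dots,\nabla^*\psi)$. Hence this function lies in $\PP$. By analyticity in $t$, the function $\varphi(x+t\nabla^*\psi(x))$ is basic for every real $t$. This proves (1).

For any $y$, the number $|\nabla^*\chi(\Psi(y))+\nabla^*\psi(y)|^2$ equals
\[
|\nabla^*\chi|^2(\Psi(y))+2\frac{d}{dt}\Big|_{t=1}\chi(y+t\nabla^*\psi(y))+|\nabla^*\psi|^2(y).
\]
By (1) this is a basic function of $y$. It vanishes at $x$, hence on the whole fiber. So $(\id+\nabla^*\chi)\circ\Psi$ is the identity on that fiber. Exchanging $\psi$ and $\chi$ completes the proof of (2).
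\end{proof}

\begin{lem}\label{L:jac}
Let $L$ be the fiber of $x\in\Omega$, let $\psi\in\PP$, and put $\Psi_t=\id+t\nabla_u\psi$.
\begin{enumerate}
\item For all $t$ outside a discrete set, $\Psi_t$ maps $L$ diffeomorphically onto a fiber $L_t\subset\Omega$.
\item For every $t$, the Jacobian $J(t)$ of $\Psi_t|_L$ is the same at all points of $L$.
\end{enumerate}
\end{lem}

\begin{proof}
Near any point and for small $t$, the method of characteristics solves the equation $\partial_t\psi_t=-\frac12|\nabla_u\psi_t|^2$ with $\psi_0=\psi$. The solution satisfies
\begin{equation}\label{E:HJ}
(\nabla_u\psi_t)\circ\Psi_t=\nabla_u\psi .
\end{equation}
The equation determines the Taylor coefficients of $\psi_t$ at $t=0$ recursively, and shows that they are restrictions of fixed elements of $\PP$.

Choose $\varphi_1,\dots,\varphi_m\in\PP$ such that the vectors $\nabla_u\varphi_i(x)$ form a basis of $E_x$, and put $\omega=\nabla_u\varphi_1\wedge\dots\wedge\nabla_u\varphi_m$. Since $m$ is maximal, $\nabla_u\varphi\wedge\omega$ vanishes identically for every $\varphi\in\PP$. By \eqref{E:HJ}, the analytic function $t\mapsto\nabla_u\psi(x)\wedge\omega(\Psi_t(x))$ vanishes to infinite order at $0$, so it is zero. For $t$ outside a discrete set we have $\Psi_t(x)\in\Omega$ and $\omega(\Psi_t(x))\ne0$. Then $\nabla_u\psi(x)\in E_{\Psi_t(x)}$, and Lemma \ref{L:move}(2) gives the first claim.

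Let $S=D_u^2\psi$. Differentiating \eqref{E:HJ} in $u$ yields
\[
(\Delta_u\psi_t)\circ\Psi_t=\tr\big(S(1+tS)^{-1}\big).
\]
By Lemma \ref{L:move}(1), the Taylor coefficients of the left side lie in $\PP$. Hence all $\tr S^k$ are basic, and so is $\det d\Psi_t=\det(1+tS)$.

Let $q$ be a chart at $x$, and write $G(\cdot)$ for the Gram determinant of the gradients of the components of a map. At a point of $L$ and for small $t$, we split $\det d\Psi_t$ into its tangential and normal factors and get
\[
J(t)^2=\det(1+tS)^2\,\frac{G(q)\circ\Psi_t}{G(q\circ\Psi_t)} .
\]
By Lemma \ref{L:move}(1), the Taylor coefficients of the right side are constant on $L$. As $J(t)^2$ is a polynomial in $t$, the second claim follows.
\end{proof}

\subsection{Volume growth}
We now combine these lemmas with the boundedness in Proposition \ref{P:soul}.

\begin{prop}\label{P:key}
We have $E_x=E$ for all $x\in\Omega$. For every $\psi\in\PP$, the map $\nabla_u\psi$ is locally constant on each fiber in $\Omega$.
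\end{prop}

\begin{proof}
We keep the notation of Lemma \ref{L:jac} and first show that $J(t)$ is bounded. The points $x$ and $\Psi_t(x)$ have the same distance to $E$. By Proposition \ref{P:soul} and Lemma \ref{L:equi}, the distance between $L$ and $L_t$ is thus bounded independently of $t$.

Let $t$ be as in Lemma \ref{L:jac}(1), and let $z\in L_t$ be nearest to $x$. By equidistance, $z-x$ is normal to $L$ at $x$ and to $L_t$ at $z$. So $z-x=\nabla\chi(x)$, where $\chi=\sum c_iq_i$ and the coefficients $c_i$ are bounded independently of $t$. Since $x-z\in H_z$, Lemma \ref{L:move}(2) shows that $\id+\nabla\chi$ is a diffeomorphism from $L$ to $L_t$. The Hessians of the $q_i$ are bounded on $L$. Hence the Jacobian of this diffeomorphism is at most a constant $C$ which does not depend on $t$.

The diffeomorphism $(\id+\nabla\chi)^{-1}\circ\Psi_t$ of $L$ moves all points by at most some number $\delta_t$, and its Jacobian is at least $J(t)/C$. If $J(t)\ge2C$, then
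\[
\vol(L\cap D_{R+\delta_t})\ge2\vol(L\cap D_R)
\]
for all $R$, contradicting \eqref{E:growth}. Thus $J$ is bounded.

Put $T=T_xL$, and let $M:T\to E$ be the differential of $\nabla_u\psi|_L$ at $x$. For an orthonormal basis $a_1,\dots,a_l$ of $T$, the number $J(t)$ is the norm of
\[
(a_1+tMa_1)\wedge\dots\wedge(a_l+tMa_l).
\]
This polynomial in $t$ is bounded, hence constant. Therefore $M$ maps $T$ to itself and is nilpotent. Put $N_x=T\cap E$, the orthogonal complement of $E_x$ in $E$. We have shown that
\begin{equation}\label{E:M}
M(T)\subset N_x .
\end{equation}
On $N_x$, the nilpotent map $M$ is the restriction of the symmetric map $D_u^2\psi(x)$. Consequently,
\[
D_u^2\psi(x)\,N_x=0\qquad\text{for all }\psi\in\PP,\ x\in\Omega .
\]
By symmetry, $D_u^2\psi(x)$ takes values in $E_x$. So $E_x$ and $N_x$ are locally independent of $u$. By analyticity, for $x=(u,v)\in\Omega$ the function $\psi(\cdot,v)$ on $E$ is invariant under translations by $N_x$.

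It remains to prove $N_x=0$, because then \eqref{E:M} gives $M=0$. Write $\psi=\sum w_j(u)m_j(v)$ with distinct monomials $m_j$. Let $\Sigma\subset E$ be the union of the supports of the Fourier transforms of the bounded functions $w_j$. If an open ball meets $\Sigma$, then the vectors $v$ for which the Fourier transform of $\psi(\cdot,v)$ vanishes on this ball form a proper algebraic subset of $V$. Using countably many balls, we find a dense set of vectors $v$ for which this Fourier transform has support exactly $\Sigma$.

For such $v$ and $x=(u,v)\in\Omega$, the set $\Sigma$ is orthogonal to $N_x$. A bounded function whose Fourier transform is supported in $N_x^\perp$ is invariant under translations by $N_x$. Hence $\partial_e\psi$ vanishes on all of $\RR^n$ for every $e\in N_x$. As $N_x$ depends continuously on $x\in\Omega$, this holds for all $x\in\Omega$. Since $\psi\in\PP$ was arbitrary, Lemma \ref{L:P} gives $N_x\subset N$, and $N=0$ by \eqref{E:N}.
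\end{proof}

\section{The group of symmetries}

Let $x\sim x'$ be points of $\Omega$. The inner products $\scal{\nabla_u\varphi,\nabla_u\psi}$ are basic and $E_x=E$. So there is a unique $g=g(x,x')\in O(E)$ with $\nabla_u\psi(x')=g\nabla_u\psi(x)$ for all $\psi\in\PP$. Lemma \ref{L:move}(1) implies
\begin{equation}\label{E:translate}
x+h\sim x'+gh\qquad\text{for all }h\in E .
\end{equation}

Let $q$ be a chart at $x$. Choose neighborhoods $U,U'\subset\Omega$ of $x,x'$ on which $q$ is a submersion with connected level sets onto the same open ball $W\subset\RR^r$. By Lemma \ref{L:equi}, the fiber of any point close to $x$ meets $U'$. After shrinking $W$, we thus have $y\sim y'$ whenever $y\in U$, $y'\in U'$ and $q(y)=q(y')$.

We say that functions $F$ on $U$ and $F'$ on $U'$ \emph{match} if both are of the form $a\circ q$ with the same smooth function $a$ on $W$. Matching pairs form an algebra. By the chain rule and Lemma \ref{L:P}, this algebra is preserved by $\Delta_u$ and $\Delta_v$.

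\begin{lem}\label{L:const}
If $y\in U$, $y'\in U'$ and $q(y)=q(y')$, then $g(y,y')=g(x,x')$.
\end{lem}

\begin{proof}
By Proposition \ref{P:key}, $g(y,y')$ depends only on $q(y)$. It defines a smooth map $\bar g:U\to O(E)$ which factors through $q$. Differentiating the identity $\psi(y+h)=\psi(y'+\bar g(y)h)$ in $h\in E$, we find $\bar g(y+h)=\bar g(y)$ for small $h$.

Fix $e\in E$ and consider the vector field $Z=\bar g^{-1}e=\sum c_j\partial_j$ on $U$, where the $\partial_j$ are the coordinate fields of $E$. The $c_j$ are functions of $q$, and we have just seen that $\partial_ic_j=0$. If $F$ and $F'$ match, then so do $ZF$ and $\partial_eF'$, by the definition of $\bar g$. Since $\partial_e$ commutes with $\Delta$, it follows that $[\Delta,Z]F=0$ for every smooth function $F$ of $q$ on $U$. Applying this to $F$, $c_i$ and $c_iF$, we obtain
\[
0=\sum_j\big(\scal{\nabla c_j,\nabla c_i}\,\partial_jF+\scal{\nabla c_j,\nabla F}\,\partial_jc_i\big)
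=\sum_j\scal{\nabla c_j,\nabla c_i}\,\partial_jF .
\]
The vectors $\nabla_uF$ span $E$ at every point of $U$. Hence $|\nabla c_i|^2=0$, and $\bar g$ is constant.
\end{proof}

Let $A$ be the smallest Laplacian algebra on $V$ containing the polynomials $\varphi(u,\cdot)$ for all $\varphi\in\PP$ and $u\in E$. Every $\varphi\in\PP$ descends to $E\times V/A$. Let $\Gamma$ be the closed subgroup of $\Iso(E)\times\Aut(A)$ which leaves all these functions invariant. By \eqref{E:action}, it consists of the pairs $(\gamma,\alpha)$ with
\begin{equation}\label{E:Gamma}
\varphi(\gamma u,\cdot)=\alpha\big(\varphi(u,\cdot)\big)\qquad\text{for all }\varphi\in\PP,\ u\in E .
\end{equation}
Let $\pi$ be the corresponding projection \eqref{E:model}. Two continuous maps on $\RR^n$ with the same fibers generate the same $\sigma$-algebra. In view of Lemma \ref{L:cont}, Theorem \ref{T:main} is therefore a consequence of the next statement.

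\begin{prop}\label{P:orbits}
The maps $\pi$ and $\Phi$ have the same fibers, and $\Gamma$ acts cocompactly on $E$.
\end{prop}

\begin{proof}
If $\pi(x)=\pi(x')$, then $x\sim x'$ by Lemma \ref{L:P}.

Conversely, let $x=(u_0,v_0)\sim x'=(u_0',v_0')$, and assume first that these points lie in $\Omega$. Put $g=g(x,x')$. For $\varphi\in\PP$ and $h\in E$, the functions $\varphi(\cdot+h)$ and $\varphi(\cdot+gh)$ match, by \eqref{E:translate} and Lemma \ref{L:const}. Consider the smallest algebra of pairs $(F,F')$ of functions on $\RR^n$ which contains these pairs and is preserved by $\Delta_v$. All its elements match. Their restrictions
\[
(p,p')=\big(F(u_0,\cdot),F'(u_0',\cdot)\big)
\]
form a subalgebra $R\subset\RR[V]\times\RR[V]$ which is preserved by $\Delta$ and contains $(|v|^2,|v|^2)$. Both projections of $R$ have image $A$, and $p(v_0)=p'(v_0')$ for all $(p,p')\in R$.

If $(0,p')\in R$, then $\Delta^k(p'^2)$ vanishes at $v_0'$ for every $k\ge0$. Hence
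\[
P_1(p'^2)(v_0')=\sum_k\frac1{k!}\Delta^k(p'^2)(v_0')=0 ,
\]
and so $p'=0$. The same holds with the two factors exchanged. Thus $R$ is the graph of some $\alpha\in\Aut(A)$, and $\alpha[v_0]=[v_0']$. Put $\gamma u=u_0'+g(u-u_0)$. Then $(\gamma,\alpha)$ satisfies \eqref{E:Gamma} by construction, and therefore $\pi(x)=\pi(x')$.

For arbitrary $x\sim x'$, choose $x_k\in\Omega$ converging to $x$. Lemma \ref{L:equi} provides $x_k'\sim x_k$ converging to $x'$. By continuity, $\pi(x)=\pi(x')$.

In particular, the fibers contained in $E$ are the $\Gamma$-orbits in $E$. They are at bounded distance from each other by Proposition \ref{P:soul}, so the action is cocompact.
\end{proof}

To deduce Corollary \ref{C:poly} we need one more property of this group.

\begin{lem}\label{L:bieb}
The projection $\Gamma\to\Iso(E)$ is injective with closed image, and the translations form a subgroup $\Gamma'$ of finite index.
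\end{lem}

\begin{proof}
By \eqref{E:Gamma}, $\gamma$ determines $\alpha$. The image is closed since $\Aut(A)$ is compact.

Let $(\gamma_k,\alpha_k)\in\Gamma$ converge to the identity. Fix $x=(u,v)\in\Omega$, and choose $v_k$ with $[v_k]=\alpha_k[v]$. The points $x_k=(\gamma_ku,v_k)$ lie in the fiber $L$ of $x$, and $g(x,x_k)$ is the linear part of $\gamma_k$. A subsequence of $x_k$ converges to a point $(u,v')\in L$ with $[v']=[v]$. All functions $\nabla_u\psi$ take the same value at this point as at $x$. By Proposition \ref{P:key}, $g(x,x_k)$ is the identity for large $k$ in the subsequence. Hence the identity component of $\Gamma$ is the group of translations along a subspace $T\subset E$.

The discrete group $\Gamma/T$ acts properly and cocompactly on $E/T$. By Bieberbach's theorem, a discrete cocompact group of Euclidean isometries has only finitely many linear parts \cite{Wol}. So the linear parts of $\Gamma$ act on $T^\perp$ through a finite group.

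Let $A_{\le d}$ be a degree truncation of $A$ which generates $A$. The action of $T$ on $A_{\le d}\otimes\mathbb C$ has finitely many weights. They span $T^*$, because by \eqref{E:Gamma} a line in $T$ acting trivially on $A$ lies in $N=0$. The linear parts of $\Gamma$ permute these weights, so they act on $T$ through a finite group as well.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:poly}]
We view $\Gamma'$ as a closed cocompact subgroup of $E$, acting on $A$ by automorphisms $\alpha_\tau$, $\tau\in\Gamma'$. Choose generators $p_1,\dots,p_k$ of $A\otimes\mathbb C$ which are common eigenvectors of the $\alpha_\tau$. Characters of $\Gamma'$ extend to $E$, so $\alpha_\tau p_j=e^{i\scal{\lambda_j,\tau}}p_j$ for some $\lambda_j\in E$. Let $\mu_1,\dots,\mu_l$ generate the discrete group of all $\mu\in E$ with $\scal{\mu,\Gamma'}\subset2\pi\mathbb Z$. The functions
\[
e^{i\scal{\mu_j,u}}\qquad\text{and}\qquad e^{i\scal{\lambda_j,u}}p_j(v)
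\]
are invariant under $\Gamma'$ and separate its orbits in $E\times V/A$.

The $\Gamma$-translates of their real and imaginary parts span a finite-dimensional representation $Q$ of the finite group $\Gamma/\Gamma'$. Evaluation gives an equivariant injection of $(E\times V/A)/\Gamma'$ into $Q^*$. Compose it with finitely many invariant polynomials which separate the orbits of $\Gamma/\Gamma'$ in $Q^*$. The resulting map on $\RR^n$ has the required form and the same fibers as $\pi$.

Finally, suppose that the $\sigma$-algebra of $f$ contains a set $S$ of finite positive measure. Then $P_11_S$ is basic, positive, and tends to $0$ at infinity. So all fibers are compact. Since the fiber of the origin is an orbit of a cocompact group in $E$, we get $E=0$. In this case the map constructed above is polynomial.
\end{proof}

\end{document}
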